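\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title{Chaos and ultrametricity in all mixed $p$-spin models with finite-variance disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the mixed $p$-spin model with an arbitrary mixture, an arbitrary external field and i.i.d.\ couplings of mean zero and variance one. We prove that its overlap array converges to that of the Ruelle probability cascade associated with the Parisi measure, up to signs when the model is symmetric under spin reversal. We also prove that the overlap between two such models converges to a constant whenever their interactions differ, which gives chaos in temperature and in disorder. No higher moment, genericity, evenness or perturbation is needed.
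\end{abstract}

\section{Introduction}

The equilibrium behavior of a mean-field spin glass is expected to depend on the law of the couplings only through their variance. For the free energy this is a theorem \cite{Tal02,GT,CH,Cha05}, and the limit is given by the Parisi formula \cite{Guerra,Tal06,P14}. The finer predictions concern overlaps. Replicas from one Gibbs measure should be organized ultrametrically, with overlaps distributed according to the Parisi measure. Replicas from two different Gibbs measures should have an essentially constant overlap.

Panchenko \cite{P13} derived ultrametricity from the Ghirlanda--Guerra (GG) identities \cite{GG}, which hold without perturbation in generic Gaussian models \cite{P10}. Auffinger and Chen \cite{AC} showed that such results pass from Gaussian couplings to couplings with four Gaussian moments. Two Gaussian moments and a finite third moment suffice in their theorem if there are no $2$-spin or $3$-spin terms. Y.-T. Chen \cite{YTC} obtained, under two moments, the GG identities for the powers that occur in the mixture, and so settled the generic case. Recently Aronow and Lopatto \cite{AL} identified the overlap array of every even mixture with Gaussian couplings, including the Sherrington--Kirkpatrick (SK) model. These results do not cover the SK model with $\pm1$ couplings, nor the pure $3$-spin model even with Gaussian couplings.

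Our first main result, Theorem \ref{thm:ultra}, removes the restrictions on the mixture and on the disorder together. For every mixture, every field and i.i.d.\ couplings of mean zero and variance one, the overlap array converges to that of the Ruelle probability cascade of the Parisi measure. The conclusion survives the addition of any independent term of size $o(N)$ to the Hamiltonian.

Our second main result concerns chaos. For Gaussian couplings, disorder chaos was proved for even mixtures in \cite{Cha09,C13} and for some other convex mixtures in \cite{C17}. A quenched form under two moments is in \cite{AC}. Temperature chaos was proved for certain rich mixtures in \cite{CP,C14} and for generic even mixtures in \cite{P16}. Aronow and Lopatto \cite{AL} proved it for the SK model at zero field and gave a criterion for other even mixtures. Theorem \ref{thm:chaos} shows, for all mixtures and fields and under two moments, that the overlap between two systems converges to a constant as soon as their interactions are not identical. The constant does not depend on the law of the disorder.

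Two limits on the scope should be noted. The comparison in \cite{AC} applies to all bounded functions of finitely many replicas, whereas ours is a weak convergence statement for overlaps. Also, for even mixtures at zero field we identify only the absolute overlaps within one system. The signs in that case are treated in \cite{AL} for Gaussian couplings.

The proof rests on a two-sided perturbation that is hidden in the disorder. Given a configuration $\si$, select the sites at which a certain local field of $\si$ is very large. At these sites another replica $\rho$ has a predictable spin, and the frequency of exceptions reveals the temperature of $\rho$. Two rounds of selection produce a vector $u(\si)$ such that $u(\si)\cdot\rho$ approximates a prescribed function of the overlap and of that temperature. Contracting $u(\si)$ with unused couplings gives an observable conjugate to this function. Guerra's interpolation \cite{Guerra} shows that the observable is self-averaging, and integration by parts then gives the GG identities, as in \cite{GG,P10}. The use of extreme local fields to separate overlap levels also appears in \cite{AL}, where it is combined with interpolation bounds for several coupled replicas. We interpolate one replica only, and this is why odd terms cause no difficulty. Identities for two coupled systems were introduced in \cite{CP}, and the equation for the limiting cross overlap comes from \cite{C13,C14}.

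Section \ref{sec:lin} constructs $u(\si)$, Section \ref{sec:avg} proves self-averaging, and Section \ref{sec:main} contains the main results. Some standard estimates are proved in the Appendix.

\section{Linear representation of functions of the overlap}\label{sec:lin}

Let $\Sigma_N=\{-1,1\}^N$. We write $\si_I=\prod_{i\in I}\si_i$ for $I\subset\{1,\dots,N\}$, and $w\cdot\rho=N^{-1}\sum_iw_i\rho_i$ for vectors in $\mathbb R^N$. Let $(\beta_p)_{p\ge2}$ be nonnegative and not all zero, with $\sum_p2^p\beta_p^2<\infty$. Put $\xi(x)=\sum_p\beta_p^2x^p$, and $b_I=\beta_p\sqrt{p!}\,N^{-(p-1)/2}$ if $|I|=p\geq 2$. For $h\in\mathbb R$, the Hamiltonian is
\begin{equation}\label{ham}
H(\si)=\sum_{|I|\ge2}b_Iy_I\si_I+h\sum_{i\le N}\si_i+W(\si).
\end{equation}
We make two assumptions throughout.
\begin{itemize}
\item[(A1)] The $y_I$ are independent, with mean zero and variance one. Their laws may depend on $N$ and $I$, but the family $(y_I^2)_{N,I}$ is uniformly integrable.
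\item[(A2)] $W$ is independent of $(y_I)$, and $\e\|W\|_\infty=o(N)$.
\end{itemize}
The main case is that of i.i.d.\ couplings and $W=0$.

For chaos we consider two such Hamiltonians $H_1,H_2$, with data $\beta_{j,p},h_j,y_{j,I},W_j$. The pairs $(y_{1,I},y_{2,I})$ are independent of each other and of $(W_1,W_2)$, and
\[
\e y_{1,I}y_{2,I}=t_p\in[0,1]\qquad\text{for }|I|=p.
\]
Symbols without a system index refer to the first system. Replicas from the two Gibbs measures are denoted by $\si^\ell$ and $\tau^\ell$, and $\la\cdot\ra$ is the average over them. We set $R_{\ell,\ell'}=\si^\ell\cdot\si^{\ell'}$ and $Q_{\ell,\ell'}=\si^\ell\cdot\tau^{\ell'}$.

\begin{example}\label{ex:tuple}
The model of \cite{AC} has an independent coupling $y_{i_1,\dots,i_p}$, with coefficient $\beta_pN^{-(p-1)/2}$, for every ordered tuple. It is of the form \eqref{ham}. Indeed, let $y_I$ be $(p!)^{-1/2}$ times the sum over the orderings of $I$. Uniform integrability is inherited, as one sees by splitting each coupling into a bounded centered part and a part that is small in $L^2$. Up to a constant, the tuples with a repeated index form a term
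\begin{equation}\label{Wform}
W(\si)=\sum_{I\ne\emptyset}w_I\si_I,\qquad w_I\text{ independent and centered},\qquad \sum_I|I|\,\e w_I^2=o(N),
\end{equation}
the last sum being at most $\sum_pp^3\beta_p^2$. By Lemma \ref{lem:tools}(a) below, \eqref{Wform} implies $\e\|W\|_\infty=o(N)$. The coupled systems of \cite{AC} fit our setting in the same way.
\end{example}

The letter $C$ denotes constants depending only on the parameters of the models, and a subscript indicates further dependence. Counting tuples with a repeated index gives, uniformly in $\si,\rho$,
\begin{equation}\label{cov}
b_I\le CN^{-1/2},\qquad\sum_{I\ni i}b_I^2\le\xi'(1),\qquad\sum_Ib_I^2\si_I\rho_I=N\xi(\si\cdot\rho)+O(1).
\end{equation}
All the arguments below hold equally if $N$ is replaced by $N+1$ in the definition of $b_I$. This will be used in the last step of the paper.

\begin{lemma}\label{lem:tools}
\begin{itemize}
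\item[(a)] Let $(x_e)_{e\in E}$ be independent and centered, and let $T\subset[-1,1]^E$ have at most $4^N$ elements. Then $\e\max_{a\in T}|\sum_ea_ex_e|\le C(N\sum_e\e x_e^2)^{1/2}$.
\item[(b)] Let $x=(x_1,x_2)$ be a centered random vector. If the first and second derivatives of $F$ are bounded by $b$ and $b^2$, then
\[
\Bigl|\e x_1F(x)-\sum_{j=1,2}\e(x_1x_j)\,\e\partial_jF(x)\Bigr|\le Cb\,\e\bigl[(|x|^2+\e|x|^2)\min(1,b|x|)\bigr].
\]
\item[(c)] Let $n\le2$ and let $A\subset\Sigma_N^n$ be nonempty and nonrandom. Then $N^{-1}\log\sum_A\exp\sum_{\ell\le n}H(\si^\ell)$ differs by $o(1)$ in $L^1$ from its expectation in the Gaussian model with covariance $N\xi(\si\cdot\rho)$, field $h$ and $W=0$.
\end{itemize}
\end{lemma}

Part (b) is the approximate integration by parts of \cite{CH,AC}. By (A1), its error is $o(b)$, uniformly in $I$, when it is applied to the couplings with $b=O(N^{-1/2})$. Thus, for linear forms with coefficients $O(b_I)$, we may integrate by parts as if the couplings were Gaussian. The total error is $o(N)$ for a sum over all $I$, and $o(1)$ for a sum over $I\ni i$.

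Let $\bar y_I$ be the variable $y_I1(|y_I|\le N^{1/8})$, centered and scaled to variance one. For large $N$ we have $|\bar y_I|\le CN^{1/8}$, and $\sup_I\e(y_I-\bar y_I)^2\to0$. Let $\bar H$ be \eqref{ham} with $\bar y_I$ in place of $y_I$ and with $W=0$. Lemma \ref{lem:tools}(a) gives
\begin{equation}\label{trunc}
\e\|H-\bar H\|_\infty=o(N).
\end{equation}

Next we introduce some auxiliary randomness, independent of the disorder. Let $\delta_I$ be i.i.d.\ and uniform on $\{0,1\}$. Assign each site independently and uniformly to one of five blocks $V_0,\dots,V_4$. Let $\nu$ be a probability measure on $[0,1]$ whose support is finite and contains $0$ and $1$. Let $(v_\alpha)$ be the weights of the corresponding Ruelle probability cascade, and $q(\alpha,\alpha')$ its overlap \cite[Chapter 2]{PB}. Let $z_1,\dots,z_N$ be independent centered Gaussian processes with covariance $\xi'(q(\alpha,\alpha'))$. For $0\le s\le1$, define
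\begin{equation}\label{Hs}
H^s(\si,\alpha)=\sum_Ib_I\bigl(\delta_I+\sqrt{1-s}\,(1-\delta_I)\bigr)\bar y_I\si_I+\sum_i\bigl(h+\sqrt{s/2}\,z_i(\alpha)\bigr)\si_i.
\end{equation}
Its Gibbs measure is proportional to $v_\alpha\exp H^s(\si,\alpha)$. Note that $H^0=\bar H$.

Fix $p$ with $\beta_p>0$. We consider three ways of sampling a pair $(\si,\rho)$, each with its own number $\beta$:
\begin{itemize}
\item[(i)] $\si$ and $\rho$ are two replicas for $H^s$, and $\beta=\beta_p$;
\item[(ii)] $\si$ is a replica for $H^s$, $\rho=\si$, and $\beta=\beta_p$;
\item[(iii)] $\si$ is a replica for $\bar H_1$, $\rho$ is a replica for $\bar H_2$, and $\beta=t_p\beta_{2,p}$.
\end{itemize}
An event has \emph{overwhelming probability} if, for large $N$, it fails with probability at most $e^{-cN}$. Here the probability is over all the randomness, and $c>0$ does not depend on $s$ or $\nu$. Put
\[
r=\si\cdot\rho,\qquad r_d=\frac5N\sum_{i\in V_d}\si_i\rho_i .
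\]
The blocks are independent of $(\si,\rho)$. Hence, for every fixed $\eta>0$, Hoeffding's inequality shows that $|r_d-r|\le\eta$ and $|V_d|\ge N/6$ with overwhelming probability. For real $x$ we write
\[
\bar x=x\ \text{ if $p$ is odd},\qquad \bar x=|x|\ \text{ if $p$ is even}.
\]

For $d=1,2,3$, a \emph{vector of level $d$} is a vector $w=w(\si)\in\mathbb R^N$ with the following properties. It is supported on $V_1\cup\dots\cup V_d$, and $\|w\|_\infty$ is bounded by a constant independent of $N$. It is a function of the blocks, of the spins of $\si$ in $V_0\cup V_1$, and of the products $\delta_I\bar y_I$ with $I\subset V_0\cup\dots\cup V_d$.

\begin{theorem}\label{thm:lin}
Let $k_0\in C[-1,1]$ with $k_0(0)=0$, let $\gamma\in\mathbb R$, and put
\begin{equation}\label{class}
k(x,\beta)=k_0(x)+\gamma\beta\sgn(x)|x|^{2p-2}.
\end{equation}
For every $\eps>0$ there is a vector $u$ of level $3$, supported on $V_3$, such that in each of the cases (i)--(iii), with overwhelming probability,
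\[
\beta\,\bigl|r^{p-1}\,u\cdot\rho-k(\bar r,\beta)\bigr|\le\eps.
\]
\end{theorem}

The vector $u$ is obtained by two applications of the following lemma. It is essential that $C_0$ does not depend on the size of $w$.

\begin{lemma}\label{lem:site}
There is a constant $C_0$ with the following property. For $d\in\{1,2\}$ and every vector $w$ of level $d$, there is a vector $u$ of level $d+1$, supported on $V_{d+1}$, such that in each of the cases (i)--(iii), with overwhelming probability,
\[
|u\cdot\rho|<1\qquad\text{and}\qquad\bigl|\artanh(u\cdot\rho)-\beta r^{p-2}\,w\cdot\rho\bigr|\le C_0.
\]
\end{lemma}

\begin{proof}
For distinct $i,j\notin V_0$, define
\begin{equation}\label{J}
J_{ij}(\si)=\frac{C_p}{N^{(p-1)/2}}\sum_{A\subset V_0,\,|A|=p-2}\delta_{A\cup\{i,j\}}\,\bar y_{A\cup\{i,j\}}\,\si_A,\qquad C_p=\frac{2\cdot5^{p-2}(p-2)!}{\sqrt{p!}}.
\end{equation}
For $i\in V_{d+1}$, put
\[
a_i=\sum_jJ_{ij}(\si)w_j,\qquad v^2=\frac{C_p^2}{2N^{p-1}}\binom{|V_0|}{p-2}\sum_jw_j^2,\qquad\omega_i=\exp\Bigl(-\frac12(a_i-1-v^2)^2\Bigr).
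\]
Note that $v\le C_w$. Let $\kappa=\beta r_0^{p-2}\,w\cdot\rho$.

\emph{Step 1: the conditional law at one site.} Condition on the blocks and fix $i\in V_{d+1}$. By \emph{row $i$} we mean the process $z_i$ together with the variables $\delta_I,\bar y_{1,I},\bar y_{2,I}$ for $I\ni i$. Let $\cF_i$ be generated by the blocks, the cascade weights, all disorder outside row $i$, and the two samples (with their cascade indices) with the $i$th spins deleted. Then $w$, $v$ and $\kappa$ are $\cF_i$-measurable. So are $\omega_{i'}$ and $\rho_{i'}$ for $i'\in V_{d+1}\setminus\{i\}$.

Let $f_1$ and $f_2$ be the coefficients of the $i$th spin in the Hamiltonians from which $\si$ and $\rho$ are sampled. Let $\la\cdot\ra_1^-$ and $\la\cdot\ra_2^-$ be the Gibbs averages with the terms containing this spin removed. These averages do not depend on row $i$. Write $f=f_2(\rho)$, suppressing cascade indices. Bayes' formula gives
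\begin{equation}\label{bayes}
\e[\omega_i1(\rho_i=\pm1)\mid\cF_i]=\frac{\e_i\,\omega_i\Gamma e^{\pm f}}{\e_i\,2\Gamma\cosh f},\qquad\Gamma=\frac{\cosh f_1(\si)}{\la\cosh f_1\ra_1^-\la\cosh f_2\ra_2^-},
\end{equation}
where $\e_i$ integrates row $i$ with respect to its original law. In case (ii) the same formula holds with $\Gamma=1/\la\cosh f_1\ra_1^-$. Under $\e_i$, the variable $a_i$ is centered with variance $v^2$. The choice of $C_p$ gives, uniformly,
\begin{equation}\label{kappa}
\mathrm{Cov}_i(a_i,f)=\frac{C_p\sqrt{p!}\,\beta}{2N^{p-1}}\sum_{A\subset V_0,\,|A|=p-2}\si_A\rho_A\sum_jw_j\rho_j+o(1)=\kappa+o(1).
\end{equation}
We claim that there is $c_w>0$ such that, for large $N$,
\begin{equation}\label{odds}
\e[\omega_i1(\rho_i=\pm1)\mid\cF_i]\ge c_w,\qquad\Bigl|\log\frac{\e[\omega_i1(\rho_i=1)\mid\cF_i]}{\e[\omega_i1(\rho_i=-1)\mid\cF_i]}-2\kappa\Bigr|\le C,
\end{equation}
where $C$ does not depend on $w$.

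\emph{Step 2: proof of \eqref{odds}.} The variable $a_i$ and all the fields are affine functions of $z_i$ and of the independent centered vectors
\[
x_I=\bigl(\delta_I\bar y_{1,I},\ (1-\delta_I)\bar y_{1,I},\ \bar y_{2,I}\bigr),\qquad I\ni i.
\]
Replace these vectors, one at a time, by Gaussian vectors with the same covariances. The third derivatives in $x_I$ of the integrands in \eqref{bayes} are bounded by $C_w(b_{1,I}+b_{2,I})^3e^{|f_1(\si)|+|f|}$. By \eqref{cov} and the truncation, the fields have bounded exponential moments at every stage of the replacement. Also $\e|x_I|^3\le CN^{1/8}$. Taylor's formula therefore shows that each expectation in \eqref{bayes} changes by at most $C_wN^{-3/8}$.

In the Gaussian case, the denominator in \eqref{bayes} is at most $C$, because $\Gamma\le\cosh f_1(\si)$. Jensen's inequality gives $\e_i\log\Gamma\ge-C$, and $\e_i\log\omega_i\ge-C_w$. By Jensen's inequality again, both numerators are bounded below by a positive constant depending only on the bound for $\|w\|_\infty$. This proves the first part of \eqref{odds}. It also shows that the replacement changes the numerators by factors $1+o(1)$.

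Represent the Gaussian row by a standard Gaussian vector $x$, and let $a$ be the coefficient vector of the linear form $a_i$, so that $|a|=v$. Every field has variance at most $C$. Hence $\log\Gamma\pm f$ is a $C$-Lipschitz function of $x$, with $C$ independent of $w$. Let $\e_\omega$ denote the law of $x$ tilted by $\omega_i$. Completing the square shows that this law is Gaussian, with mean $a$ and covariance at most the identity. In particular $\e_\omega f=\e_if+\mathrm{Cov}_i(a_i,f)$, where $\e_if$ is the external field. By Jensen's inequality and Gaussian concentration,
\[
0\le\log\e_\omega\Gamma e^{\pm f}-\e_\omega(\log\Gamma\pm f)\le C.
\]
Subtracting these two estimates and using \eqref{kappa} proves the second part of \eqref{odds}.

\emph{Step 3: summing over sites.} Let $\pi_i^\pm$ be the conditional expectation of $\omega_i1(\rho_i=\pm1)$ given the blocks, $\kappa$, and the pairs $(\omega_{i'},\rho_{i'})$ with $i'\in V_{d+1}$ and $i'<i$. All these variables are $\cF_i$-measurable. So \eqref{odds} gives $\pi_i^\pm\ge c_w$ and $|\log(\pi_i^+/\pi_i^-)-2\kappa|\le C$. Put
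\[
\Omega^\pm=\sum_{i\in V_{d+1}}\omega_i1(\rho_i=\pm1).
\]
By Azuma's inequality, with overwhelming probability both ratios $\Omega^\pm/\sum_i\pi_i^\pm$ lie in $[1/2,2]$, and $|V_{d+1}|\ge N/6$. Define
\[
u_i=\frac{N\omega_i}{\max(\sum_{i'}\omega_{i'},\,c_wN/6)}\quad\text{for }i\in V_{d+1},\qquad u_i=0\quad\text{otherwise}.
\]
This is a vector of level $d+1$. On the event just described,
\[
u\cdot\rho=\frac{\Omega^+-\Omega^-}{\Omega^++\Omega^-},\qquad\artanh(u\cdot\rho)=\frac12\log\frac{\Omega^+}{\Omega^-}\in[\kappa-C,\kappa+C].
\]
Finally, $|\kappa-\beta r^{p-2}w\cdot\rho|\le1$ with overwhelming probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lin}]
There is nothing to prove in a case with $\beta=0$. Since $\beta$ takes at most two values, the constants below can be chosen to serve all remaining cases. Every assertion in this proof holds with overwhelming probability. Fix $\eta>0$, and put
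\[
\varsigma=\sgn(r)^{p-1},\qquad x=\beta|r|^{p-1},
\]
so that $r=\varsigma\bar r$. Let $\hat\si=5\si1_{V_1}$. It is a vector of level $1$ with $\hat\si\cdot\rho=r_1$. Applying Lemma \ref{lem:site} to $L\hat\si$ gives a vector $u^L$ of level $2$ with
\[
u^L\cdot\rho=\varsigma\tanh(Lx+O(1))\qquad\text{if }|r|\ge\eta,
\]
where the $O(1)$ term is bounded independently of $L$.

Fix a threshold $a\in\mathbb R$, and consider the two vectors of level $2$
\[
w=\hat\si-au^L,\qquad\tilde w=u^L-(1-e^{-2La})u^{2L}.
\]
If $|r|\ge\eta$ and $L$ is large, then $w\cdot\rho$ is within $\eta/2$ of $\varsigma(\bar r-a)$, and
\[
\tilde w\cdot\rho=\varsigma\bigl(e^{-2La+O(1)}-e^{-2Lx+O(1)}\bigr).
\]
Let $\zeta=\bar r$ when working with $w$, and $\zeta=x$ when working with $\tilde w$. Fix $L$ large. In both cases, if $|r|\ge\eta$ and $|\zeta-a|\ge\eta$, the scalar product with $\rho$ has sign $\varsigma\sgn(\zeta-a)$ and is bounded away from zero.

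Now apply Lemma \ref{lem:site} to a large multiple of $w$ or of $\tilde w$. Since $\sgn(r)^{p-2}\varsigma=\sgn(r)$, we obtain a vector $u_a$ of level $3$ such that $|u_a\cdot\rho|<1$ and
\begin{equation}\label{step}
|u_a\cdot\rho-\sgn(r)\sgn(\zeta-a)|\le\eta\qquad\text{if }|r|\ge\eta\text{ and }|\zeta-a|\ge\eta.
\end{equation}

Let $\psi$ be Lipschitz. Choose a grid $a_1<\dots<a_m$ of spacing $4\eta$ that covers the range of $\zeta$, and a point $a_0$ at distance one below that range. On the range of $\zeta$ we can write
\[
\psi(\zeta)=\sum_{j=0}^md_j\sgn(\zeta-a_j)+O(\eta),\qquad\sum_j|d_j|\le C_\psi,\qquad\max_{j\ge1}|d_j|\le C_\psi\eta.
\]
Put $u=\sum_jd_ju_{a_j}$. At most one grid point is within $\eta$ of $\zeta$. Since $r^{p-1}\sgn(r)=\sgn(\bar r)|r|^{p-1}$, it follows from \eqref{step} that
\[
\bigl|r^{p-1}u\cdot\rho-\sgn(\bar r)|r|^{p-1}\psi(\zeta)\bigr|\le C_\psi\eta
\]
when $|r|\ge\eta$. The same bound holds when $|r|<\eta$, because both terms are then $O(\eta)$. With $\zeta=\bar r$, the functions so represented approximate every $k_0$ uniformly. With $\zeta=x$ and $\psi(x)=\gamma x$, we obtain the second term of \eqref{class}. Adding the two vectors completes the proof.
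\end{proof}

\section{Self-averaging of a conjugate observable}\label{sec:avg}

We recall the Parisi formula. For a probability measure $\nu$ on $[0,1]$, let $\Phi_\nu$ solve
\[
\partial_q\Phi_\nu=-\frac{\xi''(q)}2\bigl(\partial_{xx}\Phi_\nu+\nu([0,q])(\partial_x\Phi_\nu)^2\bigr),\qquad\Phi_\nu(1,x)=\log\cosh x.
\]
Put $\theta(x)=x\xi'(x)-\xi(x)$ and $\vartheta(\nu)=\theta(1)-\int\theta\,d\nu$. The functional
\[
\cP(\nu)=\log2+\Phi_\nu(0,h)-\vartheta(\nu)/2
\]
is weakly continuous and has a unique minimizer $\mu$, the Parisi measure \cite{ACu}. The Gaussian free energy converges to $\cP(\mu)$ \cite{Tal06,P14}. By Lemma \ref{lem:tools}(c), so does that of \eqref{ham}.

We use three further known facts. The first two concern the cascade in \eqref{Hs}, and can be found in \cite[Chapter 2 and Theorem 4.4]{PB}. The third is Talagrand's positivity principle, in the form of \cite[Theorem 1]{P07}.
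\begin{itemize}
\item[(F1)] $N^{-1}\e\log\sum_\alpha v_\alpha\prod_i2\cosh(h+z_i(\alpha))=\cP(\nu)+\vartheta(\nu)/2$.
\item[(F2)] Multiply $v_\alpha$ by $\exp F(z_1(\alpha),\dots,z_N(\alpha))$, where $F$ is nonrandom and Lipschitz, and normalize. Then the averaged law of $q_{1,2}=q(\alpha^1,\alpha^2)$ for two samples is $\nu$.
\item[(F3)] For every $\eta>0$ there is a random function $g$ on $\Sigma_N$, with $\e\|g\|_\infty\le C_\eta\sqrt N$, such that the following holds. If any fixed probability measure on $\Sigma_N$ is tilted by $e^g$, then two samples have overlap less than $-\eta$ with averaged probability at most $\eta$.
\end{itemize}

Fix $k$, $\eps$ and $u$ as in Theorem \ref{thm:lin}, and write $k_1=k(\cdot,\beta_p)$. From now on $C_u$ denotes constants that may also depend on $k$, $\eps$ and $u$. Recalling \eqref{J}, define
\[
X(\si)=5\sum_{i\in V_3}\sum_{j\in V_4}u_i(\si)J_{ij}(\si)\si_j=\sum_{I\in\mathcal C}\delta_I\bar y_Ic_I(\si).
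\]
Here $\mathcal C$ consists of the sets with one point $i$ in $V_3$, one point in $V_4$ and $p-2$ points in $V_0$, and $c_I(\si)=5C_pN^{-(p-1)/2}u_i(\si)\si_{I\setminus\{i\}}$. In particular $|c_I|\le C_ub_I$.

Let $\cA$ be generated by the blocks, all the $\delta_I$, and the $\bar y_I$ with $\delta_I=1$ and $I\cap V_4=\emptyset$. The coefficients $c_I$ are $\cA$-measurable. Given $\cA$, the remaining couplings are independent and have their original laws. We write $\e_\cA$ for the conditional expectation.

\begin{theorem}\label{thm:avg}
Let $x_*=\beta_p\bigl(k_1(1)-\int k_1\,d\mu\bigr)$. Then
\[
\limsup_{N\to\infty}\e\bigl\la|X(\si)/N-x_*|\bigr\ra\le C\eps,
\]
where $C$ does not depend on $\eps$ or $u$.
\end{theorem}

Integration by parts in $X$ produces the kernel
\[
K_\beta(\si,\rho)=\frac{\beta\sqrt{p!}}{N^{(p+1)/2}}\sum_{I\in\mathcal C}\delta_Ic_I(\si)\rho_I .
\]

\begin{lemma}\label{lem:kernel}
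In any of the cases (i)--(iii), add arbitrary random functions $U_1,U_2$ of the spins to the Hamiltonians from which $\si$ and $\rho$ are sampled. Then, under the modified sampling,
\[
\e\bigl|K_\beta(\si,\rho)-\beta k(\bar r,\beta)\bigr|\le2\eps+\frac{C_u}N\,\e\bigl(\|U_1\|_\infty+\|U_2\|_\infty\bigr)+o(1).
\]
\end{lemma}

\begin{proof}
The variables $\delta_I$, $I\in\mathcal C$, are independent of $u$. By Lemma \ref{lem:tools}(a), replacing them by $1/2$ changes $K_\beta$ by a quantity whose maximum over $(\si,\rho)$ is $o(1)$ in $L^1$. After this replacement, the kernel equals $\beta r_0^{p-2}r_4\,u\cdot\rho+o(1)$ uniformly. By Theorem \ref{thm:lin}, under the original sampling it is within $2\eps$ of $\beta k(\bar r,\beta)$, except on an event of probability at most $e^{-cN}$.

If $\|U_1\|_\infty+\|U_2\|_\infty\le cN/4$, the modification multiplies Gibbs probabilities by at most $e^{cN/2}$. The probability that this condition fails is bounded by Markov's inequality. Since $|K_\beta|\le C_u$, the lemma follows.
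\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:avg}]
Let $\eta>0$ be small. Choose $\nu$ as in \eqref{Hs} with
\[
\cP(\nu)\le\cP(\mu)+\eta,\qquad\Bigl|\int k_1\,d\nu-\int k_1\,d\mu\Bigr|\le\eta.
\]
Take $g$ from (F3), independent of everything else. For $|\lambda|\le1$, let $\la\cdot\ra_{s,\lambda}$ be the Gibbs average for $H^s+\lambda X+g$, and put
\[
\phi(s,\lambda)=\frac1N\,\e_\cA\log\sum_{\si,\alpha}v_\alpha\exp\bigl(H^s(\si,\alpha)+\lambda X(\si)+g(\si)\bigr)-\frac s4\,\vartheta(\nu).
\]
In this proof, $o(1)$ denotes a term bounded, uniformly in $s$ and $\lambda$, by an $\cA$-measurable variable whose mean tends to zero. The constants $C$ and $C_u$ do not depend on $\eta$ or $\nu$.

\emph{Step 1: the interpolation is nearly flat.} By \eqref{cov} and Lemma \ref{lem:tools}(a), uniformly in $\si$ and $\rho$,
\[
\frac1N\sum_I(1-\delta_I)b_I^2\si_I\rho_I=\frac12\xi(\si\cdot\rho)+o(1).
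\]
The function $X$ does not involve the $z_i$ or the couplings with $\delta_I=0$. We integrate by parts in these variables. By (F2), $q_{1,2}$ has law $\nu$ under $\e_\cA\la\cdot\ra_{s,\lambda}$. We obtain Guerra's formula
\begin{equation}\label{guerra}
\partial_s\phi=\frac14\,\e_\cA\la\Delta(R_{1,2},q_{1,2})\ra_{s,\lambda}+o(1),\qquad\Delta(x,q)=\xi(x)-x\xi'(q)+\theta(q).
\end{equation}
For $x,q\in[0,1]$, strict convexity gives $\Delta(x,q)\ge0$, with equality only if $x=q$. By (F3), the negative part of $\Delta$ has $\e_\cA\la\cdot\ra_{s,\lambda}$-average at most $C\eta$. Hence
\begin{equation}\label{mono}
\phi(s,\lambda)\le\phi(s',\lambda)+C\eta+o(1)\qquad\text{for }s\le s'.
\end{equation}

When $\lambda=0$, take the full expectation and continue the interpolation beyond $s=1$. That is, multiply the couplings with $\delta_I=1$ by $\sqrt{2-s}$ for $1\le s\le2$, while the cascade field remains $\sqrt{s/2}\,z_i$. The same computation applies. At $s=2$, (F1) gives the value $\cP(\nu)+o(1)$. Therefore $\e\phi(1,0)\le\cP(\mu)+C\eta+o(1)$. On the other hand, $\e\phi(0,0)=\cP(\mu)+o(1)$. Together with \eqref{mono}, this yields
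\begin{equation}\label{flat}
\sup_{0\le s\le1}\e|\phi(s,0)-\phi(0,0)|\le C\eta+o(1).
\end{equation}
Lemma \ref{lem:tools}(a) gives $\e_\cA\|X\|_\infty\le C_uN$, so $|\phi(s,\lambda)-\phi(s,0)|\le C_u|\lambda|$. Integrating \eqref{guerra} in $s$, we conclude that
\begin{equation}\label{sync}
\int_0^1\e\la|\Delta(R_{1,2},q_{1,2})|\ra_{s,\lambda}\,ds\le C\eta+C_u|\lambda|+o(1).
\end{equation}

\emph{Step 2: the derivative in $\lambda$.} For $I\in\mathcal C$ with $\delta_I=1$, the coefficient of $\bar y_I$ in the Hamiltonian is $b_I\si_I+\lambda c_I(\si)$. Integration by parts in these couplings gives
\[
\partial_\lambda\phi=\frac1N\,\e_\cA\la X\ra_{s,\lambda}=\e_\cA\bigl\la K_{\beta_p}(\si^1,\si^1)-K_{\beta_p}(\si^1,\si^2)\bigr\ra_{s,\lambda}+O(C_u|\lambda|)+o(1).
\]
Apply Lemma \ref{lem:kernel} in cases (i) and (ii), with the added function $\lambda X+g$. It replaces the two kernels by $\beta_pk_1(1)$ and $\beta_pk_1(\bar R_{1,2})$, with an $L^1$ error at most $4\eps+C_u|\lambda|+o(1)$.

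By compactness, there is $\eta_0>0$ such that $|k_1(\bar x)-k_1(q)|\le\eps$ whenever $x\ge-\eta_0$ and $|\Delta(x,q)|\le\eta_0$. Take $\eta\le\eta_0$. By \eqref{sync} and (F3), we may then replace $k_1(\bar R_{1,2})$ by $k_1(q_{1,2})$ on average over $s$. Since $q_{1,2}$ has conditional law $\nu$, we arrive at
\begin{equation}\label{dlambda}
\int_0^1\e|\partial_\lambda\phi(s,\lambda)-x_*|\,ds\le C\eps+C_u(|\lambda|+\eta)+o(1).
\end{equation}

\emph{Step 3: conclusion.} By \eqref{mono}, the quantity $\phi(0,\lambda)-\phi(0,0)-\lambda x_*$ is at most
\[
\int_0^1\bigl(\phi(s,\lambda)-\phi(s,0)-\lambda x_*\bigr)ds+\int_0^1\bigl(\phi(s,0)-\phi(0,0)\bigr)ds+C\eta+o(1).
\]
Choose $\lambda_0\in(0,1)$ with $C_u\lambda_0\le\eps$, and then $\eta\le\min(\eta_0,\lambda_0,\eps\lambda_0)$. For $\lambda=\pm\lambda_0$, the bounds \eqref{flat} and \eqref{dlambda} give
\[
\e\bigl(\phi(0,\lambda)-\phi(0,0)-\lambda x_*\bigr)_+\le C\eps\lambda_0+o(1).
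\]
By the Efron--Stein inequality, $\log\sum_\si\exp(\bar H+\lambda X)$ has variance at most $C_uN$ given $\cA$. Using also \eqref{trunc} and the bound on $\e\|g\|_\infty$, we see that $N^{-1}\log\la e^{\lambda X}\ra$ differs from $\phi(0,\lambda)-\phi(0,0)$ by $o(1)$ in $L^1$. Finally, Jensen's inequality gives
\[
\lambda_0\la|X-Nx_*|\ra\le\log2+\max_{\lambda=\pm\lambda_0}\log\la e^{\lambda(X-Nx_*)}\ra.
\]
Take expectations and divide by $N\lambda_0$.
\end{proof}

\section{Universality of the overlaps}\label{sec:main}

Both main results follow from one family of identities. As before, $p$ is any index with $\beta_{1,p}>0$, and its parity determines the meaning of the bar.

\begin{theorem}\label{thm:id}
Let $k$ be as in \eqref{class}, and put $k_1=k(\cdot,\beta_{1,p})$ and $k_2=k(\cdot,t_p\beta_{2,p})$. For $n\ge1$ and $m\ge0$, define
\begin{align*}
D_1&=\int k_1\,d\mu_1+\sum_{\ell=2}^nk_1(\bar R_{1,\ell})-nk_1(\bar R_{1,n+1}),\\
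D_2&=\sum_{\ell=1}^mk_2(\bar Q_{1,\ell})-mk_2(\bar Q_{1,m+1}).
\end{align*}
Then, uniformly over nonrandom functions $f$ of $\si^1,\dots,\si^n,\tau^1,\dots,\tau^m$ with $|f|\le1$,
\begin{equation}\label{id}
\lim_{N\to\infty}\e\bigl\la f\,(\beta_{1,p}D_1+t_p\beta_{2,p}D_2)\bigr\ra=0.
\end{equation}
\end{theorem}

\begin{proof}
Fix $\eps$, and take $u$ and $X$ as above. By Lemma \ref{lem:tools}(a), replacing $\bar y_I$ by $y_I$ for $I\in\mathcal C$ changes $X$ by a function whose expected supremum is $o(N)$. Condition on $\cA,W_1,W_2$, and integrate by parts in the pairs $(y_{1,I},y_{2,I})$, $I\in\mathcal C$. With $K_1=K_{\beta_{1,p}}$ and $K_2=K_{t_p\beta_{2,p}}$, this gives
\begin{align*}
\frac1N\e\la fX(\si^1)\ra&=\e\Bigl\la f\Bigl(\sum_{\ell\le n}K_1(\si^1,\si^\ell)-nK_1(\si^1,\si^{n+1})\Bigr)\Bigr\ra\\
&\quad+\e\Bigl\la f\Bigl(\sum_{\ell\le m}K_2(\si^1,\tau^\ell)-mK_2(\si^1,\tau^{m+1})\Bigr)\Bigr\ra+o(1).
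\end{align*}
By Theorem \ref{thm:avg}, the left side is within $C\eps+o(1)$ of $x_*\e\la f\ra$. On the right side we use Lemma \ref{lem:kernel}, with $s=0$ and with the added functions $H_j-\bar H_j$, which are controlled by \eqref{trunc}. The two terms $\beta_{1,p}k_1(1)\e\la f\ra$ cancel. Letting $N\to\infty$ and then $\eps\to0$ proves \eqref{id}.
\end{proof}

\subsection{Ultrametricity}

An array $(U_{\ell,\ell'})_{\ell\ne\ell'}$ satisfies the GG identities with marginal $\mu$ if, for every $n\ge1$, the conditional law of $U_{1,n+1}$ given $(U_{\ell,\ell'})_{\ell\ne\ell'\le n}$ is
\begin{equation}\label{GG}
\frac1n\,\mu+\frac1n\sum_{\ell=2}^n\delta_{U_{1,\ell}}.
\end{equation}
Suppose that the array is the off-diagonal part of an exchangeable positive semidefinite array, and that it satisfies these identities. Then it is ultrametric \cite{P13}, and its law is uniquely determined by $\mu$ \cite[Section 2.4]{PB}. This law is that of the overlaps of the Ruelle probability cascade with parameter $\mu$, and we denote it by $\mathrm{RPC}(\mu)$.

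\begin{theorem}\label{thm:ultra}
Assume (A1) and (A2), and let $\mu$ be the Parisi measure of $(\xi,h)$. Under $\e\la\cdot\ra$, the array $(|R_{\ell,\ell'}|)_{\ell\ne\ell'}$ converges in distribution to $\mathrm{RPC}(\mu)$. In particular, $|R_{1,2}|$ converges in distribution to $\mu$, and for every $\eps>0$,
\[
\lim_{N\to\infty}\e\bigl\la1\bigl(|R_{1,2}|+\eps\le\min(|R_{1,3}|,|R_{2,3}|)\bigr)\bigr\ra=0.
\]
If $h\ne0$, or if $\beta_p>0$ for some odd $p$, the same statements hold without absolute values.
\end{theorem}

\begin{proof}
Use \eqref{id} with $m=0$ and $\gamma=0$. Adding a constant to $k_1$ does not change $D_1$, so every continuous $k_1$ is allowed. Thus every subsequential limit of $(\bar R_{\ell,\ell'})$ satisfies the GG identities with marginal $\mu$. If the mixture has an odd term, choose $p$ odd. Then $\bar R=R$, and the proof is complete. Otherwise $\bar R=|R|$. In this case we apply the characterization above to the positive semidefinite array $(R_{\ell,\ell'}^2)$ and take square roots.

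It remains to remove the absolute values when $\xi$ is even and $h\ne0$. In the Gaussian model, $\e\la1(R_{1,2}\le0)\ra\le Ce^{-N/C}$. This is due to Talagrand \cite{Tal11}; see \cite[Theorem 7]{C17}. By Jensen's inequality, $N^{-1}\e\log\la1(R_{1,2}\le0)\ra\le-1/C+o(1)$ in that model. Apply Lemma \ref{lem:tools}(c) to $A=\{R_{1,2}\le0\}$ and to $A=\Sigma_N^2$. It follows that $\la1(R_{1,2}\le0)\ra\to0$ in probability for \eqref{ham}.
\end{proof}

\subsection{Chaos phenomena}

Let $\mu_j$ be the Parisi measure of system $j$, let $\Phi_j$ be the corresponding solution of the Parisi equation, and put $c_j=\min\supp\mu_j$. It is known that $c_j=0$ if and only if $h_j=0$; see \cite[Theorem 1]{ACp} and \cite[Section 2.3]{C17}.

When $h_1h_2\ne0$, put $\xi_{1,2}(x)=\sum_pt_p\beta_{1,p}\beta_{2,p}x^p$, and for $|x|\le\sqrt{c_1c_2}$ define
\begin{equation}\label{Lambda}
\Lambda(x)=\e\,\partial_x\Phi_1(c_1,h_1+g_1)\,\partial_x\Phi_2(c_2,h_2+g_2).
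\end{equation}
Here $(g_1,g_2)$ is centered Gaussian, with $\e g_j^2=\xi_j'(c_j)$ and $\e g_1g_2=\xi_{1,2}'(x)$. The Cauchy--Schwarz inequality shows that this is a valid covariance, and that it is nondegenerate if $|x|<\sqrt{c_1c_2}$.

\begin{theorem}\label{thm:chaos}
Let both systems satisfy (A1) and (A2), and suppose that for some $p\ge2$,
\begin{equation}\label{differ}
\beta_{1,p}\ne\beta_{2,p},\qquad\text{or}\qquad\beta_{1,p}=\beta_{2,p}>0\ \text{ and }\ t_p<1.
\end{equation}
If $h_1h_2\ne0$, assume also that $W_1,W_2$ have the form \eqref{Wform}, with independent pairs $(w_{1,I},w_{2,I})$. Then
\[
\lim_{N\to\infty}\e\bigl\la|Q_{1,1}-q|\bigr\ra=0.
\]
Here $q=0$ if $h_1h_2=0$, and otherwise $q$ is the unique fixed point of $\Lambda$.
\end{theorem}

The condition on $W_1,W_2$ holds when they vanish, and it holds for the model of Example \ref{ex:tuple}. We first show that a cross overlap is trivial if conditioning on it does not affect the GG identities. The proof duplicates replicas, in the spirit of \cite{P13}.

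\begin{lemma}\label{lem:dup}
Consider a subsequential limit of the joint law of all overlaps. Let $\mathcal G_n$ be generated by the overlaps among $\si^1,\dots,\si^n,\tau^1,\tau^2,\dots$. Suppose that $U=|R|$ satisfies \eqref{GG} conditionally on $\mathcal G_n$, with $\mu=\mu_1$, for every $n\ge1$. Then almost surely $Q_{1,1}=0$ if $h_1=0$, and $Q_{1,1}=Q_{2,1}$ if $h_1\ne0$.
\end{lemma}

\begin{proof}
Let $[a,b)$ be an interval of length $\eta$ and of positive $\mu$-measure. Let $B_n$ be the event that $U_{\ell,\ell'}\in[a,b)$ for all $\ell<\ell'\le n$. We work on $B_n$ and use ultrametricity. The events $\{U_{\ell,n+1}\ge b\}$, $\ell\le n$, are disjoint subsets of $\{U_{1,n+1}\ge a\}$, and $B_{n+1}$ is what remains when they are removed. Hence, on $B_n$,
\[
\p(B_{n+1}\mid\mathcal G_n)=1-\frac{\mu([0,a))}n-\mu([b,\infty))\ge\mu([a,b)).
\]
This probability is a positive constant. Therefore $B_n$ has positive probability and is independent of $\mathcal G_1$. Given $B_2$, it is also independent of $\mathcal G_2$.

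If $h_1=0$, take $a=0$. On $B_n$, the Gram matrix of $\si^1,\dots,\si^n$ has norm at most $1+n\eta$, so $\sum_{\ell\le n}Q_{\ell,1}^2\le1+n\eta$. By symmetry,
\[
\e Q_{1,1}^2=\e[Q_{1,1}^2\mid B_n]\le1/n+\eta.
\]
Let $n\to\infty$ and $\eta\to0$.

If $h_1\ne0$, then $U=R$ by Theorem \ref{thm:ultra}. On $B_n$, the Gram matrix differs from the constant matrix with entries $a$ by a matrix of norm at most $1+n\eta$. Put $d_\ell=Q_{\ell,1}-n^{-1}\sum_{\ell'\le n}Q_{\ell',1}$. Since $\sum_\ell d_\ell=0$, the Cauchy--Schwarz inequality gives
\[
\sum_\ell d_\ell^2=\sum_\ell d_\ell Q_{\ell,1}\le\Bigl((1+n\eta)\sum_\ell d_\ell^2\Bigr)^{1/2}.
\]
Thus $\sum_\ell d_\ell^2\le1+n\eta$, and by symmetry
\[
\e[(Q_{1,1}-Q_{2,1})^2\mid B_2]=\e[(Q_{1,1}-Q_{2,1})^2\mid B_n]\le\frac{2(1+n\eta)}{n-1}.
\]
Let $n\to\infty$ and sum over a partition into intervals of length $\eta$. This gives $\e(Q_{1,1}-Q_{2,1})^2\le2\eta$ for every $\eta>0$.
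\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chaos}]
\emph{Step 1: the two systems separate.} Condition \eqref{differ} implies
\[
\beta_{1,p}(\beta_{1,p}-t_p\beta_{2,p})+\beta_{2,p}(\beta_{2,p}-t_p\beta_{1,p})>0.
\]
After exchanging the systems if necessary, we may assume that $\beta_{1,p}>t_p\beta_{2,p}$. We pass to a subsequential limit of all overlaps.

Suppose that $t_p\beta_{2,p}>0$. Put $k_*(x)=\sgn(x)|x|^{2p-2}$, and use \eqref{id} with
\[
k(x,\beta)=(\beta-\beta_{1,p})k_*(x),\qquad n=m=1,\qquad f=k_*(\bar Q_{1,1}).
\]
Then $k_1=0$, while $k_2$ is a nonzero multiple of $k_*$. By symmetry, \eqref{id} says that $\e(k_*(\bar Q_{1,1})-k_*(\bar Q_{1,2}))^2=0$. Since $k_*$ is injective, $\bar Q_{1,1}=\bar Q_{1,2}$, and hence $D_2=0$ for every $k$.

Thus, whether or not $t_p\beta_{2,p}$ vanishes, the second term of \eqref{id} disappears. By Theorem \ref{thm:ultra}, $\bar R=|R|$ in the limit. So the hypothesis of Lemma \ref{lem:dup} holds. If $h_1=0$, the theorem follows. Otherwise $Q_{\ell,\ell'}$ does not depend on $\ell$.

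Now use \eqref{id} with the systems exchanged and with any index $p'$ for which $\beta_{2,p'}>0$. Its cross term vanishes by what we have just proved. Lemma \ref{lem:dup} therefore applies to the second system. If $h_2=0$, the theorem follows again.

We may now assume that $h_1h_2\ne0$, and that all the $Q_{\ell,\ell'}$ equal a single random variable $Q$. Let $R^1,R^2$ be the arrays of the two systems. Conditionally on any event determined by $(Q,R^2)$, the array $R^1$ is exchangeable and satisfies the GG identities with marginal $\mu_1$. The same holds with the systems exchanged. Hence
\begin{equation}\label{indep}
Q,\ R^1,\ R^2\ \text{ are independent, and }R^j\text{ has law }\mathrm{RPC}(\mu_j).
\end{equation}
Consider the event that the first $n$ replicas of system $j$ have all their overlaps in $[c_j,c_j+\eta)$, for $j=1,2$. It has positive probability and is independent of $Q$. On this event, the Cauchy--Schwarz inequality for the two averages of $n$ replicas gives $Q^2\le(c_1+\eta+1/n)(c_2+\eta+1/n)$. Therefore $|Q|\le\sqrt{c_1c_2}$ almost surely.

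\emph{Step 2: $\Lambda$ has at most one fixed point.} Put $Y_j=\partial_{xx}\Phi_j(c_j,h_j+g_j)$. By \cite[Proposition 1]{C17}, applied at the point $c_j$ of the support,
\[
\xi_j''(c_j)\,\e Y_j^2\le1.
\]
Gaussian differentiation gives $\Lambda'(x)=\xi_{1,2}''(x)\,\e Y_1Y_2$, and the Cauchy--Schwarz inequality gives $\xi_{1,2}''(x)^2\le\xi_1''(c_1)\xi_2''(c_2)$. The function $\partial_{xx}\Phi_j(c_j,\cdot)$ is continuous and positive, and $\partial_x\Phi_j$ is bounded \cite[Proposition 2]{ACu}. So $Y_j$ is not constant. If $|x|<\sqrt{c_1c_2}$, the vector $(g_1,g_2)$ is nondegenerate, and therefore $(\e Y_1Y_2)^2<\e Y_1^2\,\e Y_2^2$. Thus $|\Lambda'|<1$ in the interior of its domain, which proves the claim.

\emph{Step 3: the cavity equation.} Extend $\Lambda$ continuously to $[-1,1]$, and put $\psi(x)=x-\Lambda(x)$. Let $i=i_N$ be any sequence of sites with $\sum_{I\ni i}\e(w_{1,I}^2+w_{2,I}^2)\to0$. We claim that
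\begin{equation}\label{cav}
\lim_{N\to\infty}\e\bigl\la\psi(Q_{2,2})\bigl(\si_i^1\tau_i^1-\Lambda(Q_{2,2})\bigr)\bigr\ra=0.
\end{equation}

Remove from $H_1$ and $H_2$ all terms containing the $i$th spin. What remains is a pair of systems on $N-1$ spins, to which Step 1 applies. Along a subsequence, its overlaps converge to arrays $Q,R^1,R^2$ that satisfy \eqref{indep} and $|Q|\le\sqrt{c_1c_2}$.

The removed terms are independent of these smaller systems. By a second-order Taylor expansion, deleting the $w_{j,I}$ with $I\ni i$ changes the expectation in \eqref{cav} by $o(1)$. By interpolation and Lemma \ref{lem:tools}(b), the remaining random fields at $i$ can be replaced by Gaussian fields at a cost of $o(1)$. Their covariances are $\xi_1'$, $\xi_2'$ and $\xi_{1,2}'$ of the respective overlaps.

Now use the usual cavity approximation \cite[Theorem 1.3 and Section 3.5]{PB}, in which the Gibbs averages of the smaller systems are replaced by empirical averages over many replicas. Its error is small uniformly in $N$, and it produces a continuous function of finitely many overlaps. The expectation in \eqref{cav} therefore converges to
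\[
\e\,\psi(Q)\bigl(M_1M_2-\Lambda(Q)\bigr),\qquad M_j=\lim_{n\to\infty}\frac{\sum_{\ell\le n}\sinh(h_j+z_{j,\ell})}{\sum_{\ell\le n}\cosh(h_j+z_{j,\ell})}.
\]
Given the arrays, the $z_{j,\ell}$ are centered Gaussian. They have variance $\xi_j'(1)$, covariance $\xi_j'(R^j_{\ell,\ell'})$ within system $j$, and covariance $\xi_{1,2}'(Q)$ between the systems.

Write $z_{j,\ell}=g_j+\hat z_{j,\ell}$, with $(g_1,g_2)$ as in \eqref{Lambda} for $x=Q$. Given the arrays, the two processes $\hat z_j$ are independent of each other and of $(g_1,g_2)$. The covariance of $\hat z_j$ is that of $z_j$ minus $\xi_j'(c_j)$. The cascade representation of the Parisi solution reads
\[
\Phi_j(c_j,x)=\e\lim_{n\to\infty}\log\frac1n\sum_{\ell\le n}\cosh(x+\hat z_{j,\ell}).
\]
It is proved in \cite[Chapter 2]{PB} for finitely supported measures, and extends to $\mu_j$ by continuity. Differentiating in $x$ and using \eqref{indep}, we obtain
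\[
\e[M_1M_2\mid Q,g_1,g_2]=\partial_x\Phi_1(c_1,h_1+g_1)\,\partial_x\Phi_2(c_2,h_2+g_2).
\]
Hence $\e[M_1M_2\mid Q]=\Lambda(Q)$, and \eqref{cav} follows.

By \eqref{Wform}, we can discard $o(N)$ sites so that every sequence of remaining sites is admissible in \eqref{cav}. Averaging over $i$ gives $\e\la\psi(Q_{2,2})(Q_{1,1}-\Lambda(Q_{2,2}))\ra\to0$. Thus, in every subsequential limit of the original systems, $\e(Q-\Lambda(Q))^2=0$. So $\Lambda$ has a fixed point in $[-\sqrt{c_1c_2},\sqrt{c_1c_2}]$, and by Step 2, $Q$ equals this point almost surely.
\end{proof}

\begin{example}[SK model]
Let
\[
H(\si)=\frac{\beta}{\sqrt N}\sum_{i<j}y_{ij}\si_i\si_j+h\sum_i\si_i,
\]
where $\beta>0$ and the $y_{ij}$ are i.i.d.\ with mean zero and variance one, for instance random signs. Then $|R_{1,2}|$ converges in distribution to the Parisi measure, and the absolute overlaps are asymptotically ultrametric. For two distinct positive values of $\beta$, the same couplings and arbitrary fields, the cross overlap converges to a constant. This constant is zero if one of the fields vanishes.
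\end{example}

\begin{remark}
Condition \eqref{differ} cannot be dropped. If it fails, $h_1=h_2$ and $W_1=W_2=0$, then the two Hamiltonians coincide. By Theorem \ref{thm:ultra}, $|Q_{1,1}|$ then converges in distribution to the Parisi measure, so it concentrates only in the replica symmetric case.
\end{remark}

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:tools}]
(a) By symmetrization, the expectation is at most $2\,\e\max_{a\in T}|\sum_e\epsilon_ea_ex_e|$, where the $\epsilon_e$ are independent random signs. Given $(x_e)$, each sum is subgaussian with variance proxy $\sum_ex_e^2$. The conditional expectation of the maximum is therefore at most $(2\log(2\cdot4^N)\sum_ex_e^2)^{1/2}$. Now apply Jensen's inequality.

(b) Since $\e x_1=0$,
\[
\e x_1F(x)=\sum_j\e\,x_1x_j\int_0^1\partial_jF(sx)\,ds.
\]
For $0\le s\le1$ we have $|\partial_jF(sx)-\partial_jF(0)|\le Cb\min(1,b|x|)$. Replace $\partial_jF(sx)$ in this formula, and $\partial_jF(x)$ in the statement, by $\partial_jF(0)$. The two resulting expressions are equal, and the errors have the stated bound.

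(c) By (A2) we may take $W=0$. The Efron--Stein inequality bounds the variance of the logarithm by $C\sum_Ib_I^2\le CN$. To compare the means, interpolate between the two random parts with weights $\sqrt s$ and $\sqrt{1-s}$. Apply (b) to the $y_I$, and exact integration by parts to the Gaussian process. By \eqref{cov} the main terms cancel up to $O(1)$, and by (A1) the errors sum to $o(N)$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AL} P. M. Aronow and P. Lopatto. Overlap structure of mixed even $p$-spin models. arXiv:2609.17442, 2026.

\bibitem{ACp} A. Auffinger and W.-K. Chen. On properties of Parisi measures. \emph{Probab. Theory Related Fields} 161, 2015.

\bibitem{ACu} A. Auffinger and W.-K. Chen. The Parisi formula has a unique minimizer. \emph{Comm. Math. Phys.} 335, 2015.

\bibitem{AC} A. Auffinger and W.-K. Chen. Universality of chaos and ultrametricity in mixed $p$-spin models. \emph{Comm. Pure Appl. Math.} 69, 2016. arXiv:1410.8123.

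\bibitem{CH} P. Carmona and Y. Hu. Universality in Sherrington--Kirkpatrick's spin glass model. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 42, 2006.

\bibitem{Cha05} S. Chatterjee. A simple invariance theorem. arXiv:math/0508213, 2005.

\bibitem{Cha09} S. Chatterjee. Disorder chaos and multiple valleys in spin glasses. arXiv:0907.3381, 2009.

\bibitem{C13} W.-K. Chen. Disorder chaos in the Sherrington--Kirkpatrick model with external field. \emph{Ann. Probab.} 41, 2013.

\bibitem{C14} W.-K. Chen. Chaos in the mixed even-spin models. \emph{Comm. Math. Phys.} 328, 2014.

\bibitem{C17} W.-K. Chen. Variational representations for the Parisi functional and the two-dimensional Guerra--Talagrand bound. \emph{Ann. Probab.} 45, 2017. arXiv:1501.06635.

\bibitem{CP} W.-K. Chen and D. Panchenko. An approach to chaos in some mixed $p$-spin models. \emph{Probab. Theory Related Fields} 157, 2013.

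\bibitem{YTC} Y.-T. Chen. Universality of Ghirlanda--Guerra identities and spin distributions in mixed $p$-spin models. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 55, 2019.

\bibitem{GG} S. Ghirlanda and F. Guerra. General properties of overlap probability distributions in disordered spin systems. Towards Parisi ultrametricity. \emph{J. Phys. A} 31, 1998.

\bibitem{Guerra} F. Guerra. Broken replica symmetry bounds in the mean field spin glass model. \emph{Comm. Math. Phys.} 233, 2003.

\bibitem{GT} F. Guerra and F. L. Toninelli. The thermodynamic limit in mean field spin glass models. \emph{Comm. Math. Phys.} 230, 2002.

\bibitem{P07} D. Panchenko. A note on Talagrand's positivity principle. \emph{Electron. Commun. Probab.} 12, 2007.

\bibitem{P10} D. Panchenko. The Ghirlanda--Guerra identities for mixed $p$-spin model. \emph{C. R. Math. Acad. Sci. Paris} 348, 2010.

\bibitem{P13} D. Panchenko. The Parisi ultrametricity conjecture. \emph{Ann. of Math.} 177, 2013.

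\bibitem{PB} D. Panchenko. \emph{The Sherrington--Kirkpatrick Model}. Springer, 2013.

\bibitem{P14} D. Panchenko. The Parisi formula for mixed $p$-spin models. \emph{Ann. Probab.} 42, 2014.

\bibitem{P16} D. Panchenko. Chaos in temperature in generic $2p$-spin models. \emph{Comm. Math. Phys.} 346, 2016.

\bibitem{Tal02} M. Talagrand. Gaussian averages, Bernoulli averages, and Gibbs' measures. \emph{Random Structures Algorithms} 21, 2002.

\bibitem{Tal06} M. Talagrand. The Parisi formula. \emph{Ann. of Math.} 163, 2006.

\bibitem{Tal11} M. Talagrand. \emph{Mean Field Models for Spin Glasses, Volume II}. Springer, 2011.

\end{thebibliography}

\end{document}
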